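\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rmk}[equation]{Remark}
\newcommand{\bH}{\mathbb H}
\newcommand{\br}{\mathbb R}
\newcommand{\bc}{\mathbb C}
\newcommand{\bq}{\mathbb Q}
\newcommand{\bz}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Length multiplicities]{Length multiplicities and self-joinings of hyperbolic lattices}
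\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge2$, we construct closed non-arithmetic hyperbolic $n$-manifolds whose length spectra have exponentially growing mean multiplicities, at a rate arbitrarily close to the one known for arithmetic manifolds. For surfaces we also give a criterion for exponential growth in terms of Lyapunov exponents, which yields examples of arithmetic dimension three. As applications, we obtain closed non-arithmetic surfaces whose Weyl remainder is $\Omega(T^{1/2-\e})$ and whose number variance violates the random matrix prediction, and non-arithmetic lattices in every dimension with the cusp set of an arithmetic lattice. The proofs use the $L^1$-metric on the self-joining of a lattice over the places of its field of definition.
\end{abstract}

\maketitle

\section{Introduction}

Arithmetic hyperbolic manifolds have far fewer geodesic lengths than closed geodesics. We show that this property does not characterize them in any dimension. We first recall what is known.

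\subsection*{Arithmetic manifolds}
Let $M$ be a hyperbolic $n$-orbifold of finite volume. Let $\cN_M(L)$ be the number of \emph{distinct} lengths at most $L$ of closed geodesics in $M$, and set
$$\alpha(M)=\limsup_{L\to\infty}\frac1L\log\cN_M(L).$$
The number of closed geodesics of length at most $L$ is asymptotic to $e^{(n-1)L}/((n-1)L)$. We therefore say that $M$ has \emph{exponential growth of mean multiplicities} if $\alpha(M)<n-1$. Put
$$a_2=\tfrac12,\qquad a_3=1,\qquad a_n=\lceil n/2\rceil\quad(n\ge4).$$
In all cases $a_n<n-1$.

\begin{thm}[\cite{Bo}, \cite{LS}, \cite{Ma}, \cite{Gr}]
If $M$ is arithmetic, and non-compact when $n\ge4$, then $\alpha(M)\le a_n$.
\end{thm}

For surfaces, these multiplicities are the standard explanation of the exceptional eigenvalue statistics of arithmetic groups \cite{Sa}. This raises the problem of how far they extend beyond the arithmetic case.

Bogomolny and Schmit \cite{BS} found numerical and heuristic evidence of exponential growth for some Hecke triangle groups. Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{BCDT} proved it for semi-arithmetic surfaces of arithmetic dimension two which admit a modular embedding; further examples of that kind appear in \cite{Co}. Here a Fuchsian lattice is \emph{semi-arithmetic} if its traces are algebraic integers and its invariant trace field is totally real. Its \emph{arithmetic dimension} is the number of real places at which it is unbounded. For arithmetic dimension at least three, Zuevsky \cite{Zu} gives a sufficient condition, and notes that no group is known to satisfy it. We know of no earlier non-arithmetic example with $n\ge3$, and of none with $n=2$ that is not semi-arithmetic.

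\subsection*{Non-arithmetic manifolds}
Our main result provides both.

\begin{thm}\label{main}
Let $n\ge2$ and $\e>0$. There are infinitely many commensurability classes of closed non-arithmetic hyperbolic $n$-manifolds $M$ with
$$\alpha(M)\le a_n+\e .$$
For $n=2$, these surfaces are not semi-arithmetic.
\end{thm}

\begin{Rmk}
Schmutz \cite{Sc} conjectured that a Fuchsian lattice with $O(X)$ traces in $[-X,X]$ is arithmetic; see \cite{Ha} for the non-uniform case. By Theorem \ref{main}, the hypothesis cannot be relaxed to $O(X^{1+\e})$ for any fixed $\e>0$.
\end{Rmk}

\subsection*{A general criterion for surfaces}
Let $\Ga<\PSL_2(\br)$ be a lattice with algebraic traces. Each place of its invariant trace field gives an action of $\Ga$ on $\bH^3$ or on a tree. We write $\La(\Ga)$ for the sum of the Lyapunov exponents of these actions, weighted by local degrees, over all places but the defining one (Def.~\ref{lyap}). The normalization gives the defining place the exponent $1$.

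\begin{thm}\label{crit}
If $\La(\Ga)<1$, then $\Ga\backslash\bH^2$ has exponential growth of mean multiplicities.
\end{thm}

No integrality or modular embedding is assumed. For triangle groups, $\La(\Ga)$ can be computed.

\begin{cor}\label{tri}
The triangle groups
$$(2,7,\infty),\ (2,9,\infty),\ (2,18,\infty),\ (2,3,19),\ (2,3,23),\ (2,3,27)$$
have arithmetic dimension three and exponential growth of mean multiplicities.
\end{cor}

We do not know whether the converse of Theorem \ref{crit} holds, or whether there are semi-arithmetic examples in every arithmetic dimension.

\subsection*{Two applications}
Let $M$ be a closed hyperbolic surface of area $A$, with Laplace eigenvalues $\frac14+r_j^2$. Set
$$S(T)=\#\{j:0\le r_j\le T\}-\frac{AT^2}{4\pi},\qquad
V(T,\delta)=\frac1T\int_0^T\big(S(r+\delta)-S(r)\big)^2dr .$$
Thus $V$ is the number variance for windows containing about $T\delta$ eigenvalues. For non-arithmetic $M$, the random matrix heuristic (\cite{BGS}, \cite{Sa}) predicts that $V$ has order $\log(T\delta)$ when $T^{-1}\ll\delta\ll1$. Power lower bounds for $S$ and $V$ were proved for arithmetic surfaces in \cite{He} and \cite{LS}. The lower bounds known for arbitrary surfaces are logarithmic (\cite{He}, \cite{JPT}).

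\begin{thm}\label{var}
For every $\e>0$, there are infinitely many commensurability classes of closed non-arithmetic hyperbolic surfaces such that, for all large $T$,
$$V(T,\delta)\ge\delta^2T^{1-\e}\qquad\text{whenever } T^{-1}\le\delta\le(\log T)^{-1}.$$
In particular, $S(T)=\Omega(T^{1/2-\e})$.
\end{thm}

So on these surfaces the prediction fails by a power of $T$ throughout the range $T^{-1/2+\e}\le\delta\le(\log T)^{-1}$. The theorem says nothing about the spacings of consecutive eigenvalues.

The second application concerns cusps. Long and Reid \cite{LR} discovered non-arithmetic Fuchsian lattices with cusp set $\mathbb P^1(\bq)$, and Lou, Tan and Vo \cite{LTV} found infinitely many commensurability classes of them. We know of no earlier examples in higher dimensions.

\begin{thm}\label{cusp}
Let $q$ be an isotropic rational quadratic form of signature $(n,1)$, $n\ge2$. There are infinitely many commensurability classes of non-arithmetic lattices in $\operatorname{SO}(q,\br)$ whose cusp set is exactly the set of rational isotropic lines.
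\end{thm}

Taking for $q$ minus the determinant on $2\times2$ Hermitian matrices, we get, for each imaginary quadratic field $K$, non-arithmetic lattices in $\PSL_2(\bc)$ with cusp set $\mathbb P^1(K)$.

\subsection*{On the proofs}
Edwards, Lee and Oh \cite{ELO} count tori by volume. They regard several representations of a group as a single group, the self-joining, and observe that a product of radii is governed by the $L^1$-metric on the product of the spaces. We use this idea with one representation for each place of a number field. The trace of an element lies in a box with one side for each place. The volume of that box is governed by the $L^1$-displacement of the element, and it bounds the number of available traces. Counting traces through their conjugates goes back to \cite{Bo} and \cite{LS}, and it underlies \cite{BS} and \cite{BCDT} as well.

For Theorem \ref{main} we build lattices whose self-joining has its limit cone very close to the axis of the defining place, so that the $L^1$-length barely exceeds the hyperbolic length. The construction is a doubling in the manner of \cite{Ag} and \cite{BT}, with the mirrors far apart instead of close together. For Theorem \ref{crit} we replace the uniform Schwarz--Pick bound of \cite{BCDT} by an estimate for typical elements, using the Poincar\'e series of a linear form close to the hyperbolic length.

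\subsection*{Organization}
\begin{itemize}
\item Section \ref{s2} bounds the number of traces of given volume.
\item Section \ref{s3} constructs the lattices.
\item Section \ref{s4} proves Theorems \ref{main} and \ref{cusp}.
\item Sections \ref{s5} and \ref{s6} prove Theorem \ref{crit} and Corollary \ref{tri}.
\item Section \ref{s7} proves Theorem \ref{var}.
\end{itemize}

\section{The volume of a trace}\label{s2}

Let $k$ be a number field. For a place $v$, let $|\cdot|_v$ extend the usual absolute value of $\bq_v$, and set $n_v=[k_v:\bq_v]$. Let $\Sigma$ be a finite set of places containing the Archimedean ones, and let $\cO_\Sigma$ be the ring of $\Sigma$-integers.

\begin{lem}\label{box}
For all real numbers $X_v\ge1$ $(v\in\Sigma)$ and $H\ge1$,
\begin{gather*}
\#\{x\in\cO_\Sigma:|x|_v\le X_v\text{ for all }v\in\Sigma\}\ll\prod_{v\in\Sigma}X_v^{n_v},\\
\#\Big\{x\in\cO_\Sigma:\prod_{v\in\Sigma}\max(1,|x|_v)^{n_v}\le H\Big\}\ll H(\log 2H)^{\#\Sigma}.
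\end{gather*}
\end{lem}

\begin{proof}
The ring $\cO_\Sigma$ is discrete in $\prod_{v\in\Sigma}k_v$, so its translates of a small neighborhood of $0$ are disjoint. The translates by points of the first set lie in a box of Haar measure $\ll\prod X_v^{n_v}$. This gives the first bound. The second set is covered by $O((\log2H)^{\#\Sigma})$ boxes in which each $X_v$ is a power of $2$ and $\prod X_v^{n_v}\ll H$.
\end{proof}

\begin{Def}
If $t^2\in k$, the \emph{volume} of $t$ is
$$\Vol(t)=\prod_v\max(1,|t^2|_v)^{n_v/2},$$
where $v$ runs over all places of $k$.
\end{Def}

\begin{prop}\label{count}
Let $\Ga<\SL_2(\bc)$ be finitely generated, with $(\tr\ga)^2\in k$ for all $\ga\in\Ga$. There is $B>0$ such that, for $H\ge1$,
$$\#\{t\in\tr\Ga:\Vol(t)\le H\}\ll H(\log2H)^B .$$
\end{prop}

\begin{proof}
The ring generated by the traces is finitely generated \cite[\S3.5]{MR}. Hence the traces lie in one number field and are integral outside finitely many places. A number field has finitely many subfields, so there are finitely many fields $k(t)$ with $t\in\tr\Ga$. If $t,\tau\ne0$ have squares in $k$ and $k(t)=k(\tau)$, then $t/\tau\in k$.

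Thus, for a suitable $\Sigma$, every trace has the form $t=\tau x$, with $\tau\neq0$ in a fixed finite set and $x\in\cO_\Sigma$. Since $\prod_{v\in\Sigma}\max(1,|x|_v)^{n_v}\ll\Vol(t)$, Lemma \ref{box} applies.
\end{proof}

\section{Lattices with slowly growing denominators}\label{s3}

\subsection*{Notation}
Fix $n\ge2$. We treat two cases together.
\begin{itemize}
\item \emph{Closed case:} $k=\bq(\sqrt2)$, $\cO=\bz[\sqrt2]$ and $q=x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$. The conjugate form is positive definite, so $q$ is anisotropic over $k$.
\item \emph{Cusped case:} $k=\bq$, $\cO=\bz$ and $q$ is as in Theorem \ref{cusp}.
\end{itemize}
Let $\langle\cdot,\cdot\rangle$ be the bilinear form with $\langle x,x\rangle=q(x)$. After scaling $q$ in the cusped case, it takes values in $\cO$ on $E=\cO^{n+1}$. Let $\bH^n$ be a sheet of $\{q=-1\}$, and let $G$ be its stabilizer in $\operatorname{O}(q,\br)$. Then $\Ga_0=G\cap\GL_{n+1}(\cO)$ is a lattice, cocompact in the closed case. We write $\Ga_0(N)$ for its principal congruence subgroup of level $N$.

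A vector $u$ with $q(u)>0$ defines a hyperplane $H_u=u^\perp\cap\bH^n$ and a reflection $r_u(x)=x-2\langle x,u\rangle u/q(u)$. We have
\begin{equation}\label{formulas}
\sinh d(x,H_u)=\frac{|\langle x,u\rangle|}{\sqrt{q(u)}},\qquad
\cosh d(H_u,H_{u'})=\frac{|\langle u,u'\rangle|}{\sqrt{q(u)q(u')}},
\end{equation}
the latter whenever its right side exceeds $1$.

Fix orthogonal vectors $f_1,f_2\in E$ such that $q(f_1)$ and $q(f_2)$ are positive rational integers. A nonconstant integer polynomial has infinitely many prime divisors. So infinitely many primes $p\nmid2q(f_1)$ divide $q(f_1)+a^2q(f_2)$ for some $a\in\bz$. For such $p$ and $a$, put
$$e_1=f_1,\qquad e=f_1+af_2,\qquad m=q(e_1)q(e)\in\bz .$$
The rational number $4\langle e_1,e\rangle^2/m=4q(f_1)/q(e)$ has denominator divisible by $p$.

The next proposition bounds the displacement of $\ga$ at the finite places by an arbitrarily small multiple of its displacement in $\bH^n$. The essential point is that $m$ does not depend on $R$.

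\begin{prop}\label{lattice}
For every $R>0$ there are a lattice $\Ga<G\cap\GL_{n+1}(k)$, cocompact in the closed case, and a point $o\in\bH^n$, with the following properties.
\begin{enumerate}
\item For every $\ga\in\Ga$, the matrix $m^{\lfloor d(o,\ga o)/R\rfloor+1}\ga$ has entries in $\cO$.
\item Some element of $\Ga$ has translation length $\ell$ with $2\cosh\ell\in k$ non-integral at a prime above $p$.
\end{enumerate}
\end{prop}

\subsection*{Choice of the mirrors}
The lattice $\Ga_0(m)$ contains a loxodromic element whose attracting point is not in $\partial H_{e_1}$ and whose repelling point is not in $\partial H_e$. Applying a high power of it to $e$, we get $e_2\in\Ga_0(m)e$ with
$$R_0:=d(H_{e_1},H_{e_2})\ge R .$$
For an integer $N$, let $\mathcal U=\Ga_0(N)e_1\cup\Ga_0(N)e_2$. The family $\{H_u:u\in\mathcal U\}$ is locally finite. Indeed, the vectors $u\in\mathcal U$ with $H_u$ meeting a compact set are bounded in every embedding of $k$, and they lie in $E$.

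\begin{lem}\label{sep}
If $N$ is large, then any two distinct $u,u'\in\mathcal U$ satisfy one of the following:
\begin{enumerate}
\item[(a)] $d(H_u,H_{u'})\ge R_0$;
\item[(b)] $u$ and $u'$ lie in the same $\Ga_0(N)$-orbit, and $u'-u=Nw$ for a nonzero isotropic $w\in E$ orthogonal to $u$.
\end{enumerate}
In both cases $H_u\cap H_{u'}=\emptyset$. Case \textup{(b)} occurs only in the cusped case.
\end{lem}

\begin{proof}
We may assume $u=e_i$ and $u'=\ga e_j$ with $\ga\in\Ga_0(N)$. The number $y=\langle e_i,\ga e_j\rangle-\langle e_i,e_j\rangle$ lies in $N\cO$. In the closed case its Galois conjugate is bounded independently of $N$ and $\ga$, by the Cauchy--Schwarz inequality for the conjugate form. Hence either $y=0$ or $|y|\gg N$. If $y\neq0$, then (a) holds for large $N$ by \eqref{formulas}.

If $y=0$ and $i\ne j$, then $d(H_u,H_{u'})=R_0$. If $y=0$ and $i=j$, then $\langle u,u'\rangle=q(u)=q(u')$, which gives (b). In this last case a common point of $H_u$ and $H_{u'}$ would be orthogonal to $w$. But no point of $\bH^n$ is orthogonal to a nonzero isotropic vector.
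\end{proof}

\subsection*{Proof of Proposition \ref{lattice}}
Fix $N$ as in Lemma \ref{sep}, with $N^2>2m\sinh^2R$. Consider the common perpendicular segment of $H_{e_1}$ and $H_{e_2}$. A hyperplane $H_u$ meeting its interior would be at distance less than $R_0$ from both. This is impossible for $u\in\mathcal U$, since hyperplanes from different orbits are at distance at least $R_0$. Thus $H_{e_1}$ and $H_{e_2}$ are walls of one component $P$ of $\bH^n-\bigcup_{u\in\mathcal U}H_u$.

Let $W$ be generated by the reflections in the walls of $P$. These walls are disjoint and locally finite. By Poincar\'e's theorem for reflection groups \cite{Vi}, $W$ is discrete and permutes simply transitively the tiles of a tiling of $\bH^n$ by copies of $\overline P$.

The stabilizer $\Ga_P$ of $P$ in $\Ga_0(N)$ normalizes $W$. So $\Ga=W\Ga_P$ is a discrete group, and $\Ga\backslash\bH^n=\Ga_P\backslash\overline P$. The map $\Ga_P\backslash\overline P\to\Ga_0(N)\backslash\bH^n$ is injective on the interior, and it is proper by local finiteness. Hence $\Ga$ is a lattice, cocompact in the closed case.

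The element $r_{e_1}r_{e_2}\in\Ga$ has translation length $2R_0$, and
$$2\cosh2R_0=4\langle e_1,e_2\rangle^2/m-2 .$$
Since $e_2\equiv e\bmod mE$, this differs from $4\langle e_1,e\rangle^2/m$ by an element of $\cO$. This proves (2).

To prove (1), fix $o\in P$ and let $\ga\in\Ga$. The segment $[o,\ga o]$ passes through tiles $P_0=P,P_1,\dots,P_J=\ga P$. Write $P_i=r_{u_1}\cdots r_{u_i}P$, where $u_i\in\mathcal U$ and $u_i\ne u_{i+1}$. Then
$$\ga=r_{u_1}\cdots r_{u_J}\,\ga',\qquad\ga'\in\Ga_P\subset\GL_{n+1}(\cO).$$
Let $x_i\in H_{u_i}$ be the image of the $i$-th crossing point under $(r_{u_1}\cdots r_{u_i})^{-1}$. Then $d(x_i,x_{i+1})$ is the distance between consecutive crossing points. Cut the sequence $1,\dots,J$ into blocks, between $i$ and $i+1$ whenever $d(x_i,x_{i+1})\ge R$. There are at most $\lfloor d(o,\ga o)/R\rfloor+1$ blocks. It therefore suffices to show that the product $g$ of the reflections in one block satisfies $mgE\subset E$.

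This is clear for a block with one element, because $q(u_i)$ divides $m$. In a longer block, consecutive vectors satisfy Lemma \ref{sep}(b). So we are in the cusped case, and $u_{i+1}-u_i=Nw_i$. By \eqref{formulas},
$$|\langle x_i,w_i\rangle|,\ |\langle x_{i+1},w_i\rangle|\le\sqrt m\,(\sinh R)/N .$$
Isotropic vectors $w,w'$ satisfy $|\langle w,w'\rangle|\le2|\langle x,w\rangle\langle x,w'\rangle|$ for every $x\in\bH^n$. Taking $x=x_{i+1}$, we see that the integer $\langle w_i,w_{i+1}\rangle$ has absolute value less than $1$. It vanishes, so $w_i$ and $w_{i+1}$ are proportional.

Consequently all $u_i$ in the block lie in $u+\bz w$, where $u$ is the first of them and $w\in E$ is primitive, isotropic and orthogonal to $u$. Put
$$E'=E+q(u)^{-1}(\bz u+\bz w).$$
Then $\langle E',u_i\rangle\subset\bz$ and $u_i/q(u_i)\in E'$, so every reflection in the block preserves $E'$. Hence $mgE\subset mE'\subset E$. \qed

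\begin{lem}\label{classes}
The lattices of Proposition \ref{lattice} are neither arithmetic nor, for $n=2$, semi-arithmetic. As $p$ varies, with any choice of $R=R(p)$, they fall into infinitely many commensurability classes.
\end{lem}

\begin{proof}
Consider the set of rational primes above which $e^{\ell}$ fails to be a unit, for some translation length $\ell$ of the lattice. This set is a commensurability invariant, since passing to a power of an element replaces $e^\ell$ by a power. It is empty for arithmetic and semi-arithmetic lattices. For $\Ga$ it contains $p$ by (2), and it consists of divisors of $m$ by (1).
\end{proof}

\section{Proof of the main theorem}\label{s4}

\subsection*{Proof of Theorem \ref{main}}
Take $\Ga$ from the closed case of Proposition \ref{lattice}. Replace it by a torsion-free, orientation-preserving subgroup of finite index, and let $M=\Ga\backslash\bH^n$. By Lemma \ref{classes}, it suffices to prove
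\begin{equation}\label{goal}
\alpha(M)\le a_n+C_n(\log m)/R
\end{equation}
with $C_n$ depending only on $n$, and then to take $R$ large for each $p$.

Since $M$ is compact, each length $\ell\le L$ is realized by some $\ga\in\Ga$ with $d(o,\ga o)\le L+O(1)$. There is thus a power $D$ of $m$, depending only on $L$, such that
$$D\ll m^{L/R}\qquad\text{and}\qquad D\ga\text{ has entries in }\cO$$
for all these $\ga$. Two eigenvalues of $\ga$ are $e^{\pm\ell}$, and the others have modulus $1$. The Galois conjugate of $\ga$ preserves a definite form, so all of its eigenvalues have modulus $1$.

\emph{The case $n\ge4$.} Let $c_i$ be the $i$-th elementary symmetric function of the eigenvalues of $\ga$. Since $\ga\in\operatorname{SO}(q)$, we have $c_i=c_{n+1-i}$. So $\ell$ is determined by the $c_i$ with $1\le i\le\lceil n/2\rceil$. Each of them is $O(e^L)$, has bounded Galois conjugate, and lies in $D^{-(n+1)}\cO$. By Lemma \ref{box},
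$$\cN_M(L)\ll\big(e^LD^{2(n+1)}\big)^{\lceil n/2\rceil},$$
which gives \eqref{goal}.

\emph{The cases $n=2,3$.} View $\Ga$ in $\PSL_2(\bc)$, and let $t$ be the trace of a lift of $\ga$. Then $t^2=2+z+z^{-1}$, where $z=e^{\ell+i\theta}$ and $\theta$ is the rotation angle. Both $z$ and $z^{-1}$ are products of two eigenvalues of the matrix $\ga\in\operatorname{SO}(q)$. Therefore $D^2t^2$ is an algebraic integer, and $t^2$ has modulus at most $4$ in every embedding sending $\sqrt2$ to $-\sqrt2$.

If $n=2$, then $t^2=1+c_1$ lies in $k':=k$. If $n=3$, put $k'=k\big(\sqrt{-\sqrt2}\big)$. Since $-\sqrt2$ is the discriminant of $q$, the second exterior power of $k^4$ splits over $k'$ into the two eigenspaces of the Hodge star. The trace of $\ga$ on one of them is $1+z+z^{-1}$, so again $t^2\in k'$.

In both cases $k'$ has exactly one place above the defining place of $k$, and its local degree is $n-1$. Computing volumes in $k'$, which has degree at most $4$, we get
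$$\Vol(t)\ll e^{(n-1)L/2}D^4 .$$
The trace $t$ determines $\ell$, and $a_n=(n-1)/2$. So Proposition \ref{count} gives \eqref{goal}. \qed

\subsection*{Proof of Theorem \ref{cusp}}
Take $\Ga$ from the cusped case of Proposition \ref{lattice}, with $R>\log m$, and pass to its orientation-preserving subgroup. If $\ga\in\Ga$ is parabolic, its unipotent part $\ga_u$ is a rational matrix. The fixed isotropic line of $\ga$ is the image of $(\ga_u-1)^2$, so it is rational.

For the converse we use a descent on denominators, as in \cite{LR}. Let $w\in E$ be a nonzero isotropic vector whose line is not a cusp. Every boundary point of a lattice is either parabolic or conical \cite{Bow}. So there are $\ga_j\in\Ga$ such that $d_j=d(o,\ga_jo)\to\infty$ and $\ga_jo$ stays within bounded distance of the ray from $o$ to $[w]$. Then
$$\|\ga_j^{-1}w\|\asymp|\langle o,\ga_j^{-1}w\rangle|=|\langle\ga_jo,w\rangle|\ll e^{-d_j}.$$
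On the other hand, $m^{\lfloor d_j/R\rfloor+1}\ga_j^{-1}w$ is a nonzero integer vector. Hence $1\ll m^{d_j/R}e^{-d_j}$, which contradicts $R>\log m$. Lemma \ref{classes} completes the proof. \qed

\section{The Lyapunov criterion}\label{s5}

\subsection*{The self-joining}
Let $\Ga<\PSL_2(\br)$ be a lattice with algebraic traces, and let $M=\Ga\backslash\bH^2$. Let $k$ be the field generated by the squares of the traces, with defining place $v_0$. After conjugation in $\PSL_2(\bc)$, the matrix entries lie in a finite extension of $k$. Choose a place of this extension above each place of $k$. Let $\Sigma$ be a finite set of places of $k$, containing the Archimedean ones, outside which all traces are integral.

For $v\in\Sigma-\{v_0\}$ we get an action $\rho_v$ of $\Ga$ on a space $X_v$. This space is $\bH^3$ if $v$ is Archimedean, and a Bruhat--Tits tree otherwise. We scale its metric $d_v$ so that an element with eigenvalues $\lambda^{\pm1}$ has translation length $2\big|\log|\lambda|_v\big|$. The self-joining is
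$$\Ga_\rho=\big\{\big(\ga,(\rho_v(\ga))_v\big):\ga\in\Ga\big\}.$$
It acts on $\bH^2\times\prod_vX_v$, which we equip with the $L^1$-metric $d+\sum_vn_vd_v$.

There are Lipschitz $\rho_v$-equivariant maps $F_v:\bH^2\to X_v$. To see this, first define $F_v$ on a family of disjoint cusp horoballs. If $v$ is Archimedean, the cusp group remains parabolic, and we use an equivariant isometric embedding. If $v$ is finite, it fixes a point, and we use a constant map. Then extend $F_v$ by geodesic coning over an invariant triangulation of the cocompact remainder, sending elliptic fixed points to fixed points of their stabilizers.

Set
$$\mathsf D(x,y)=\sum_{v\in\Sigma-\{v_0\}}n_v\,d_v(F_vx,F_vy).$$
This is a $\Ga$-invariant pseudometric on $\bH^2$, and $\mathsf D\le C_0d$ for some $C_0$. Fix $o\in\bH^2$ with trivial stabilizer. Translation length is at most displacement, so
\begin{equation}\label{L1}
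\Vol(\tr\ga)\ll\exp\tfrac12\big(d(o,\ga o)+\mathsf D(o,\ga o)\big).
\end{equation}

Let $p_t(x,y)$ be the kernel of $e^{t\Delta}$ on $\bH^2$, and put
$$\mathsf E_t=\frac1{\operatorname{area}M}\int_M\int_{\bH^2}p_t(x,y)\,\mathsf D(x,y)\,dy\,dx .$$
By the triangle inequality, $\mathsf E_t$ is subadditive in $t$.

\begin{Def}\label{lyap}
We set $\La(\Ga)=\lim_{t\to\infty}\mathsf E_t/t$.
\end{Def}

This limit does not depend on the maps $F_v$. Indeed, the distance between two choices is a Lipschitz function on $M$, hence integrable.

\subsection*{A Poincar\'e series estimate}
Write $\La=\La(\Ga)$. The following proof uses the standard perturbation argument for Markov operators with a spectral gap.

\begin{prop}\label{ld}
For every $\eta>0$ there is $s>0$ such that, for $R\ge1$,
$$\sum_{\ga\in\Ga,\ d(o,\ga o)\le R}e^{s\mathsf D(o,\ga o)}\ll R^{1/2}e^{(1+s(\La+\eta))R}.$$
\end{prop}

\begin{proof}
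Fix $T\ge1$ with $\mathsf E_T\le(\La+\eta/2)T$. For $0\le s\le1$, let $K_s$ be the operator on $L^2(M)$ given by the symmetric invariant kernel $p_T(x,y)e^{s\mathsf D(x,y)}$. The kernel $p_T$ has Gaussian decay and $\mathsf D\le C_0d$. So Schur's test shows that, in operator norm,
$$K_s=K_0+sQ+O(s^2),$$
where $Q$ is the bounded operator with kernel $p_T\mathsf D$.

Let $\mathbf 1$ be the positive constant function of norm one. Then $K_0\mathbf 1=\mathbf 1$ and $\langle Q\mathbf 1,\mathbf 1\rangle=\mathsf E_T$. The Laplacian of $M$ has a spectral gap, so $K_0$ has norm $\theta<1$ on $\mathbf 1^\perp$. For a unit vector $f=c\mathbf 1+g$ with $g\perp\mathbf 1$, we obtain
$$\langle K_sf,f\rangle\le1-(1-\theta)\|g\|^2+s\mathsf E_T+O(s\|g\|+s^2)\le1+s\mathsf E_T+O(s^2).$$
As the kernel is symmetric and nonnegative, this also bounds $\|K_s\|$. Fix $s>0$ so small that $\|K_s\|\le e^{s(\La+\eta)T}$. The semigroup law and the triangle inequality give, for $j\ge1$,
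\begin{equation}\label{moment}
\int_M\int_{\bH^2}p_{jT}(x,y)e^{s\mathsf D(x,y)}dy\,dx\ll\langle K_s^j\mathbf 1,\mathbf 1\rangle\le e^{s(\La+\eta)jT}.
\end{equation}

By \cite[Thm.~3.1]{DM}, with $r=d(x,y)$,
$$p_t(x,y)\asymp t^{-1}(1+r)(1+r+t)^{-1/2}\,e^{-t/4-r/2-r^2/4t}.$$
In particular $p_{jT}(x,y)\gg j^{-1/2}e^{-jT}$ when $|r-jT|\le T+2$.

Let $B$ be a ball of radius at most $1$ about $o$ which embeds in $M$. Restrict the integral in \eqref{moment} to $x\in B$ and $y\in\ga B$, where $(j-1)T\le d(o,\ga o)\le jT$. This shows that the sum of $e^{s\mathsf D(o,\ga o)}$ over these $\ga$ is $\ll j^{1/2}e^{(1+s(\La+\eta))jT}$. Now sum over $j\le R/T+1$.
\end{proof}

\subsection*{Proof of Theorem \ref{crit}}
Choose $\eta>0$ with $\La+2\eta<1$, and take $s$ from Proposition \ref{ld}. Every closed geodesic meets a fixed compact subset of $M$. So each length at most $L$ is realized by some $\ga$ with $d(o,\ga o)\le R$, where $R=L+O(1)$.

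By Proposition \ref{ld}, the number of such $\ga$ with $\mathsf D(o,\ga o)>(\La+2\eta)R$ is $O(R^{1/2}e^{(1-s\eta)R})$. All the others satisfy $\Vol(\tr\ga)\ll e^{(1+\La+2\eta)R/2}$ by \eqref{L1}, and Proposition \ref{count} bounds the number of their traces. Therefore
$$\alpha(M)\le\max\Big(1-s\eta,\ \frac{1+\La+2\eta}2\Big)<1. \eqno\qed$$

\section{Triangle groups}\label{s6}

The exponents of triangle groups are ratios of areas (cf.~\cite{BM}). We include a short derivation.

\begin{lem}\label{holo}
Let $F:\bH^2\to\bH^2$ be holomorphic and equivariant under a representation of $\Ga$. Let $\lambda$ be the mean over $M$ of its hyperbolic Jacobian $J_F$. Then
$$\frac1{\operatorname{area}M}\int_M\int_{\bH^2}p_t(x,y)\,d(Fx,Fy)\,dy\,dx=\lambda t+O(1).$$
\end{lem}

\begin{proof}
Fix $x$, and let $u(z)=2\log\cosh(d(Fx,z)/2)$. In polar coordinates one checks that $\Delta u=1$, and $u(z)=d(Fx,z)+O(1)$. By the Schwarz--Pick lemma $F$ is $1$-Lipschitz. So $u\circ F$ is Lipschitz, and its Laplacian $J_F$ is bounded. Hence
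$$\int p_t(x,y)\,u(Fy)\,dy=\int_0^t\!\int p_\tau(x,y)J_F(y)\,dy\,d\tau .$$
The mean of the right side over $x\in M$ is $\lambda t$.
\end{proof}

\subsection*{Proof of Corollary \ref{tri}}
Let $\Ga$ be the triangle group with angles $\pi/2$, $\pi/b$, $\pi/c$, where $b\in\{3,\infty\}$ and $c\ge7$. Its traces are algebraic integers, so it has a fixed point in each tree $X_v$. Thus the finite places contribute nothing to $\La(\Ga)$.

We have $k=\bq(\cos(2\pi/c))$. Its Archimedean places are real, and are indexed by the integers $1\le j<c/2$ prime to $c$. At the place $j$, the three standard generators have squared traces $0$, $4\cos^2(\pi/b)$ and $4\cos^2(\pi j/c)$. These values determine the representation up to conjugacy. It is the one given by the triangle with angles $\pi/2$, $\pi/b$, $\pi j/c$. Put
$$A_j=\tfrac12-\tfrac1b-\tfrac jc ,$$
which is nonzero since $j$ is prime to $c\ge7$.

If $A_j<0$, the triangle is spherical. The representation is then bounded and contributes nothing. If $A_j>0$, the triangle is hyperbolic, of area $\pi A_j$. The Riemann map from the original triangle onto it extends, by Schwarz reflection, to an equivariant holomorphic map $\bH^2\to\bH^2$ \cite{CW}. Its mean Jacobian is $A_j/A_1$. By Lemma \ref{holo},
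$$\La(\Ga)=\sum_{j>1,\ (j,c)=1,\ A_j>0}\frac{A_j}{A_1}.$$
The six groups have the following data.
$$\begin{array}{c|cccccc}
(b,c)&(\infty,7)&(\infty,9)&(\infty,18)&(3,19)&(3,23)&(3,27)\\ \hline
j\text{ with }A_j>0&1,2,3&1,2,4&1,5,7&1,2,3&1,2,3&1,2,4\\
\La(\Ga)&4/5&6/7&3/4&8/13&16/17&6/7
\end{array}$$
Each is unbounded at exactly three real places, and Theorem \ref{crit} applies. \qed

\section{Number variance}\label{s7}

Theorem \ref{var} follows from Theorem \ref{main} and the next proposition, with $\alpha$ close to $1/2$. For the assertion about $S(T)$, take $\delta=1/\log T$ and note that $V(T,\delta)\le4\sup_{0\le r\le T+1}S(r)^2$. The proof adapts the positivity argument used for arithmetic groups in \cite{LS} and \cite{JN}.

\begin{prop}
Let $M$ be a closed hyperbolic surface with $\cN_M(L)\ll e^{\alpha L}$, where $\frac12\le\alpha<1$. For all large $T$ and $T^{-1}\le\delta\le(\log T)^{-1}$,
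$$V(T,\delta)\gg\delta^2\,T^{1/\alpha-1}.$$
\end{prop}

\begin{proof}
Define $L$ by $e^{\alpha L}=c_1T$, where $0<c_1<1$ will be chosen below. Until then, implied constants do not depend on $c_1$. For large $T$ we have $L\ge2$ and $\delta(L+1)\le3$.

Fix a smooth $\phi\ge0$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Put
$$\Phi(x)=\int\phi(u-L)e^{ixu}du,\qquad
Z(t)=\sum_\ga\frac{\ell_\ga^0}{2\sinh(\ell_\ga/2)}\,\phi(\ell_\ga-L)\,e^{it\ell_\ga}.$$
The sum runs over oriented closed geodesics, and $\ell^0_\ga$ is the primitive length. We estimate $I=\int w(t)|Z(t)|^2dt$ in two ways, where $w(t)=\max(0,1-2|t|/T)$.

\emph{Lower bound.} The Fourier transform of $w$ is nonnegative and equals $T/2$ at $0$. So after expanding $|Z|^2$ we may keep only the pairs of geodesics of equal length. By the prime geodesic theorem, $Z(0)\gg e^{L/2}$. The Cauchy--Schwarz inequality gives
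\begin{equation}\label{lower}
I\ge\frac T2\cdot\frac{Z(0)^2}{\cN_M(L+1)}\gg Te^{(1-\alpha)L}=c_1^{-1}e^L .
\end{equation}

\emph{Upper bound.} Let $\tilde S$ be the odd primitive of the even measure
$$\sum_{r_j\ge0}(\boldsymbol\delta_{r_j}+\boldsymbol\delta_{-r_j})-\frac A{2\pi}\,r\tanh(\pi r)\,dr,$$
where $\boldsymbol\delta_x$ is the unit mass at $x$. The Selberg trace formula \cite{He}, applied to the test function $\phi(|u|-L)e^{it|u|}$, reads
$$Z(t)=\int\Phi(t-r)\,d\tilde S(r)+Y(t).$$
Here $Y(t)$ is the contribution of the finitely many eigenvalues below $1/4$, so $|Y(t)|\ll e^{L/2}(1+|t|)^{-1}$.

Write $\Phi(x)=\Psi(x+\delta)-\Psi(x)$, where
$$\Psi(x)=\int\frac{\phi(u-L)}{e^{i\delta u}-1}\,e^{ixu}du .$$
On $0\le\delta u\le3$, the function $\delta u/(e^{i\delta u}-1)$ and each of its derivatives in $u$ are bounded uniformly in $\delta$. Hence $|\Psi'(x)|\ll\delta^{-1}(1+|x|)^{-10}$. With $U(r)=\tilde S(r+\delta)-\tilde S(r)$, integration by parts gives
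$$Z(t)-Y(t)=\int\Psi'(t-r)\,U(r)\,dr .$$
By the Cauchy--Schwarz inequality,
$$|Z(t)-Y(t)|^2\ll\delta^{-2}\int(1+|t-r|)^{-10}\,U(r)^2\,dr.$$

Weyl's law gives $|U(r)|\ll1+r^2$. So the range $|r|>T$ contributes $O(\delta^{-2}T^{-4})=O(1)$ to $I$. For $r>0$ we have $U(r)=S(r+\delta)-S(r)+O(\delta e^{-r})$, and $U(-r-\delta)=U(r)$ almost everywhere. Thus $\int_{-T}^TU^2\ll TV(T,\delta)+\delta$, and
\begin{equation}\label{upper}
I\ll e^L+T+\delta^{-2}\,T\,V(T,\delta).
\end{equation}

Now fix $c_1$ so small that the term $e^L$ in \eqref{upper} accounts for at most half of the lower bound \eqref{lower}. Since $e^L\asymp T^{1/\alpha}$ and $\alpha<1$, the term $T$ is negligible. We conclude that $\delta^{-2}TV(T,\delta)\gg T^{1/\alpha}$.
\end{proof}

\end{document}
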